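\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbf C}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Tr}{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\begin{document}

\title[Projections with prescribed expectation]{All or nothing in a subfactor: projections with prescribed expectation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An operator version of the problem of finding a set with given marginals reads: for an inclusion $N\subset M$ of II$_1$ factors, which scalars are conditional expectations of projections in $M$? Popa answered this in 1989 for index below four. For larger index he found all such scalars outside the window $[t,1-t]$, where $t(1-t)=[M:N]^{-1}$. We show that for every extremal subfactor, hence for every irreducible one, the whole window occurs. This completes the computation of Popa's invariant for these subfactors. More generally, each $b\in N$ with $t\le b\le 1-t$ is the expectation of a projection. The proof adapts the marginal-preserving exchanges of Korman and McCann, with their count of volumes replaced by a count of dimensions in the symmetric enveloping algebra.
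\end{abstract}

\maketitle

\section{Introduction}

A function $0\le h\le 1$ on the unit square has the same two marginals as the indicator of some set \cite{Lorentz} \cite{GKRS}. Korman and McCann \cite{KM} trace this `all or nothing' phenomenon to a local construction. Any set of positive area contains the corners of many congruent rectangles, and moving mass from one diagonal of these rectangles to the other changes neither marginal. Such exchanges lower the cost of any competitor which is not extreme, and this is how they prove uniqueness in capacity constrained transport. In a von Neumann algebra, projections play the role of sets and conditional expectations that of marginals. For a maximal abelian subalgebra of a II$_1$ factor, the question of which operators are marginals of projections is Kadison's carpenter problem \cite{Kadison}. Ravichandran \cite{Rav} showed that all positive contractions are. For a subfactor of finite Jones index \cite{Jones} there are obstructions, and the question is delicate even for constant marginals.

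Here is the precise problem. Let $N\subset M$ be II$_1$ factors, let $E:M\to N$ be the trace-preserving conditional expectation, and put $\lambda=[M:N]^{-1}$. Popa \cite{Po89} introduced the invariant
\[
\Lambda(M,N):=\{\alpha\in[0,1]\mid E(f)=\alpha 1\ \mbox{for some projection}\ f\in M\}
\]
in connection with the construction of commuting squares. He computed it when $[M:N]<4$, where it is finite, and for locally trivial subfactors. When $[M:N]\ge4$, define $t\le\frac12$ and a sequence $\alpha_k$ increasing to $t$ by
\begin{equation}\label{E:t}
t(1-t)=\lambda,\qquad \alpha_0=0,\qquad \alpha_{k+1}=\frac{\lambda}{1-\alpha_k}.
\end{equation}
Popa proved that the points of $\Lambda(M,N)$ outside $[t,1-t]$ are exactly the $\alpha_k$ and $1-\alpha_k$. The interior of this window was left undetermined.

Particular subfactors supply particular points of the window. For instance, $\frac12$ occurs for $N\subset N\otimes M_4(\C)$. But to our knowledge no interior point was known to occur for a general irreducible subfactor of finite index greater than four. The closest result we know concerns the inclusion $N\subset N\otimes\C^n$, in which the larger algebra is not a factor. Kruglyak, Rabanovich and Samo\u{\i}lenko \cite{KRS} found the scalars which are sums of $n$ projections on a Hilbert space, and Ozawa \cite[Appendix]{MR} realized their interval of values in the hyperfinite II$_1$ factor. In infinite index, approximate solutions follow from Popa's asymptotic orthogonalization \cite{Po19}.

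We prove that every extremal subfactor with $4\le[M:N]<\infty$ satisfies
\begin{equation}\label{E:answer}
\Lambda(M,N)=\{\alpha_k\mid k\ge0\}\ \cup\ [t,1-t]\ \cup\ \{1-\alpha_k\mid k\ge0\}
\end{equation}
(Corollary \ref{C:Lambda}). Thus $\Lambda(M,N)$ depends on the index alone. In fact any $b\in N$ with $t\le b\le1-t$ is the marginal of a projection (Theorem \ref{T:main}), and projections with nearly the right marginal lie near exact solutions (Theorem \ref{T:stable}). Extremality cannot be omitted.

The argument follows the plan of \cite{KM}. We first find perturbations which almost preserve the marginal and are supported in a prescribed corner (Lemma \ref{L:exchange}). They exist once the corner has larger dimension than the constraint, as measured by the trace on Popa's symmetric enveloping algebra \cite{Po94} \cite{Po99}. For a projection of trace $\alpha$ this comparison reads $\alpha(1-\alpha)>\lambda$, which describes the open window. We then use these exchanges to lower the cost $\|E(f)-b\|_2^2$ of any projection whose marginal is too far from $b$. For matrix algebras this cost is the squared norm of a moment map, and the analysis of its critical points is familiar from \cite{Kirwan} \cite{King}. In a II$_1$ factor the minimum need not be attained a priori, so we use a quantitative form of that analysis (Proposition \ref{P:optimizer}) which is strong enough to be iterated.

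\section{Assumptions}

Throughout, $M$ is a II$_1$ factor with normalized trace $\tau$, and $N\subset M$ is a unital von Neumann subalgebra with trace-preserving expectation $E$. We write $\|x\|_2=\tau(x^*x)^{1/2}$. On $L^2(M)$ we have the left and right multiplications $L_x$ and $R_x$, and the projection $e_N$ extending $E$. The basic construction $M_1$ is the von Neumann algebra generated by $M=\{L_x\}$ and $e_N$. It carries a semifinite trace with $\Tr(xe_Ny)=\tau(xy)$. Standard facts about it are taken from \cite{Jones} \cite{PP}.

\subsection{Assumptions on the inclusion}
Unless otherwise stated, one of the following holds.
\begin{itemize}
\item[(A1)] $N$ is a subfactor, $4\le[M:N]<\infty$, and the inclusion is \emph{extremal}: the normalized traces of $M$ and of $N'$ agree on $N'\cap M$. Here $\lambda=[M:N]^{-1}$.
\item[(A2)] $M'\cap M_1$ contains no nonzero projection of finite trace. Here we set $\lambda=0$.
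\end{itemize}
In both cases $t\in[0,\frac12]$ is given by \eqref{E:t}. An irreducible subfactor ($N'\cap M=\C$) of index at least four satisfies (A1) if its index is finite, and (A2) otherwise.

Extremality will be used only through the following theorem of Popa \cite{Po94} \cite[\S\S1--2]{Po99}, on which the construction of the symmetric enveloping algebra rests.
\begin{itemize}
\item[(P)] \emph{If $N\subset M$ is an extremal inclusion of II$_1$ factors of finite index, then the $C^*$-algebra $\cA\subset B(L^2(M))$ generated by $e_N$ and all $L_x,R_x$ with $x\in M$ has a tracial state.}
\end{itemize}

\subsection{Assumption on the marginal}
The prescribed marginal is a self-adjoint element $b\in N$. At first we keep its spectrum narrow:
\begin{itemize}
\item[(B)] $\beta_0\le b\le\beta_1$ for constants $0<\beta_0\le\beta_1<1$ with $\beta_0(1-\beta_1)>\lambda$.
\end{itemize}
Let $\cP$ denote the set of projections in $M$ of trace $\tau(b)$. It is non-empty, and is complete and of diameter at most one for $\|\cdot\|_2$. The cost of $f\in\cP$ is
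\[
F(f):=\|E(f)-b\|_2^2\le 1.
\]

\section{Existence: every optimizer is nearly feasible}

The first lemma is the operator counterpart of \cite[Lemma 3.1]{KM}.

\begin{lem}[Exchange in a prescribed corner]\label{L:exchange}
Let $p,q\in M$ and $e,e'\in N$ be projections with
\[
\tau(p)\tau(q)>\lambda\,\tau(e)\tau(e').
\]
Then for each $\sigma>0$ there is $S\in pMq$ with $\|eE(S)e'\|_2<\sigma\|S\|_2$.
\end{lem}

\begin{proof}
Suppose instead that $\|eE(S)e'\|_2\ge\sigma\|S\|_2$ for all $S\in pMq$.

Assume (A1), and let $\varphi$ be the tracial state given by (P). The operators $P=L_pR_q$ and $P'=L_eR_{e'}e_N$ are projections in $\cA$, since $e_N$ commutes with left and right multiplication by $N$. Recall that every positive tracial functional on a II$_1$ factor is a multiple of its trace. Applying this to $x\mapsto\varphi(L_xR_q)$ and then to $x\mapsto\varphi(R_x)$ gives $\varphi(P)=\tau(p)\tau(q)$. The same reasoning in $N$ gives $\varphi(P')=\tau(e)\tau(e')\varphi(e_N)$. The II$_1$ factor $M_1$ is the linear span of $Me_NM$, so it lies in $\cA$, and hence $\varphi(e_N)=\lambda$. Thus $\varphi(P)>\varphi(P')$.

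Our supposition says $PP'P\ge\sigma^2P$. So $PP'P$ is invertible in $P\cA P$, and $W=P'P(PP'P)^{-1/2}\in\cA$ satisfies $W^*W=P$ and $WW^*\le P'$. This forces $\varphi(P)\le\varphi(P')$, a contradiction.

Under (A2) we use the averaging argument of \cite{Po06}. Shrinking the nonzero projections $p$ and $q$, we may assume $p=vv^*$ and $q=v^*v$ with $v\in M$. Put $d=ve_Nv^*$. For each unitary $u$ of $pMp$,
\[
\Tr(e_Nudu^*)=\|E(uv)\|_2^2\ge\sigma^2\tau(p).
\]
Let $d'\ge0$ be the element of least $L^2(\Tr)$ norm in the weakly closed convex hull of the $udu^*$. It lies in $pM_1p$, commutes with $pMp$ and has finite trace, and it is nonzero by the last display. Choose partial isometries $v_1=p,v_2,\dots,v_n\in M$ with $v_i^*v_i\le p$ and $\sum v_iv_i^*=1$. Then $\sum v_id'v_i^*$ is a nonzero positive element of $M'\cap M_1$ with finite trace. One of its spectral projections contradicts (A2).
\end{proof}

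For the rest of this section, (A1) and (A2) enter only through this lemma. Its statement is unchanged when $\tau$ is multiplied by a constant. It therefore holds, with the same $\lambda$, for each corner $eNe\subset eMe$ cut out by a nonzero projection $e\in N$, and so do its consequences below.

We shall also need a classical estimate of Davis and Kahan \cite{DK}.

\begin{lem}[Separated spectra]\label{L:DK}
Let $A$ and $B$ be bounded self-adjoint operators, $s$ real and $g>0$. Then $P=1_{[s+g,\infty)}(A)$ and $Q=1_{(-\infty,s]}(B)$ satisfy $\|QP\|\le\|A-B\|/g$.
\end{lem}

\begin{proof}
Differentiating $e^{u(B-s)}QPe^{-u(A-s)}$ in $u$ shows
\[
QP=\int_0^\infty e^{u(B-s)}Q(A-B)Pe^{-u(A-s)}\,du.
\]
The integrand has norm at most $\|A-B\|e^{-ug}$.
\end{proof}

The next proposition is the heart of the matter. It allows the cost to be tilted by a linear term of size $\kappa$, and what counts is that the exponent in its conclusion exceeds one.

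\begin{propn}[Every optimizer is nearly feasible]\label{P:optimizer}
Assume {\rm (B)}. There are $\kappa_*\in(0,1)$ and $C<\infty$, depending only on $\beta_0,\beta_1,\lambda$, with the following property. Let $0<\kappa\le\kappa_*$, and let $w=w^*\in M$ have $\|w\|\le\kappa$. If $f$ minimizes $G(f):=F(f)-2\tau(wf)$ on $\cP$, then $F(f)\le C\kappa^{4/3}$.
\end{propn}

\begin{proof}
By (B) we can fix $\epsilon>0$ and $\theta\in(0,1)$ such that $\beta_0-2\epsilon$ and $1-\beta_1-2\epsilon$ are positive and
\begin{equation}\label{E:theta}
\lambda\le\theta^2(\beta_0-2\epsilon)(1-\beta_1-2\epsilon).
\end{equation}
Fix an integer $J\ge1$ with $\theta^J<\frac12$, and set
\[
K=J+\Big(\sum_{k\ge0}(k+1)^2\theta^k\Big)^{1/2},\qquad g=3\kappa^{2/3},\qquad\sigma=\kappa/g.
\]
Note that $\sigma^2=g/27$. Take $\kappa_*$ so small that $6Kg\le\epsilon$; then also $\sigma^2\le\epsilon$. Write
\[
r=E(f)-b\in N,\qquad y=r-w\in M,
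\]
so that $\tau(r)=0$ and $\|y-r\|\le\kappa$.

\smallskip
\emph{Step 1: first and second variations.} For every $f'\in\cP$,
\begin{equation}\label{E:expand}
0\le G(f')-G(f)=\|E(f'-f)\|_2^2+2\tau(y(f'-f)).
\end{equation}
Take $f'=e^{uh}fe^{-uh}$ with $h=-h^*\in M$ and $u$ real. The term of first order in $u$ gives $\tau(h[f,y])=0$ for all such $h$. Hence $y$ commutes with $f$. Now take $h=S-S^*$ with $S\in(1-f)Mf$. Then
\[
f'=f+u(S+S^*)+u^2(SS^*-S^*S)+O(u^3).
\]
Since $\|E(S+S^*)\|_2\le2\|E(S)\|_2$, the term of second order in \eqref{E:expand} gives
\begin{equation}\label{E:second}
\tau(yS^*S)-\tau(ySS^*)\le2\|E(S)\|_2^2\qquad\mbox{for all }S\in(1-f)Mf.
\end{equation}

\smallskip
\emph{Step 2: exchanging surplus for deficit.} Let
\[
U(s)=\tau(1_{[s,\infty)}(r)),\qquad V(s)=\tau(1_{(-\infty,s]}(r))
\]
denote the two tails of $r$. We claim that
\begin{equation}\label{E:tails}
U(s+2g)\,V(s'-2g)\le\theta^2\,U(s)\,V(s')
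\end{equation}
whenever $s'\le s$, $s\ge-\epsilon$ and $s'\le\epsilon$. To prove this, introduce the projections
\begin{align*}
e_+&=1_{[s,\infty)}(r), & e_-&=1_{(-\infty,s']}(r),\\
q&=f\,1_{[s+g,\infty)}(y), & p&=(1-f)\,1_{(-\infty,s'-g]}(y),\\
\tilde e_+&=1_{[s+2g,\infty)}(r), & \tilde e_-&=1_{(-\infty,s'-2g]}(r).
\end{align*}
Those in the first and last rows belong to $N$. By Lemma \ref{L:DK}, applied to $r$ and $y$, each of the four products
\begin{equation}\label{E:four}
(1-e_+)q,\qquad(1-e_-)p,\qquad(f-q)\tilde e_+,\qquad(1-f-p)\tilde e_-
\end{equation}
has norm at most $\sigma$. Since $\tau(f\tilde e_+)=\tau((b+r)\tilde e_+)\ge(\beta_0-\epsilon)\tau(\tilde e_+)$, the third product gives
\[
\tau(q)\ge\tau(q\tilde e_+)=\tau(f\tilde e_+)-\|(f-q)\tilde e_+\|_2^2\ge(\beta_0-2\epsilon)\,U(s+2g).
\]
Likewise $\tau((1-f)\tilde e_-)\ge(1-\beta_1-\epsilon)\tau(\tilde e_-)$, and the fourth product gives
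\[
\tau(p)\ge(1-\beta_1-2\epsilon)\,V(s'-2g).
\]

If \eqref{E:tails} failed, these bounds and \eqref{E:theta} would yield $\tau(p)\tau(q)>\lambda\tau(e_-)\tau(e_+)$. Lemma \ref{L:exchange} would then provide $S\in pMq\subset(1-f)Mf$ with $\|e_-E(S)e_+\|_2<\sigma\|S\|_2$. The first two products in \eqref{E:four} show $\|S-e_-Se_+\|_2\le2\sigma\|S\|_2$. As $E(e_-Se_+)=e_-E(S)e_+$, we get $\|E(S)\|_2<3\sigma\|S\|_2$. On the other hand $qyq\ge(s+g)q$ and $pyp\le(s'-g)p$. So \eqref{E:second} would imply
\[
2g\|S\|_2^2\le\tau(yS^*S)-\tau(ySS^*)<18\sigma^2\|S\|_2^2=\tfrac23g\|S\|_2^2,
\]
which is absurd. This proves \eqref{E:tails}.

\smallskip
\emph{Step 3: the tails decay geometrically.} Let $r_\pm$ be the positive and negative parts of $r$. For $a\ge0$ with $a+2Jg\le\epsilon$, we claim
\begin{equation}\label{E:minus}
U(-a)\ge\tfrac12\quad\Longrightarrow\quad\|r_-\|_2\le a+2Kg.
\end{equation}
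Put $s_j=-a-2jg$. Then $U(s_0)/U(s_J)\ge\frac12>\theta^J$, so some $j\in\{1,\dots,J\}$ has $U(s_{j-1})\ge\theta U(s_j)>0$. Using \eqref{E:tails} with $s=s_j$ shows $V(s'-2g)\le\theta V(s')$ for every $s'\le s_J$. Thus $V(s_J-2kg)\le\theta^k$ for all $k\ge0$, and
\[
\|r_-\|_2\le|s_J|+\|(r-s_J)_-\|_2\le a+2Jg+2g\Big(\sum_{k\ge0}(k+1)^2\theta^k\Big)^{1/2}.
\]
This is \eqref{E:minus}. The statement \eqref{E:tails} is unchanged when $r$ is replaced by $-r$, so for the same values of $a$ we also have
\begin{equation}\label{E:plus}
V(a)\ge\tfrac12\quad\Longrightarrow\quad\|r_+\|_2\le a+2Kg.
\end{equation}

One of $U(0)$ and $V(0)$ is at least $\frac12$, and by symmetry we may suppose it is $U(0)$. Then \eqref{E:minus} gives $\|r_-\|_2\le2Kg$. Since $\tau(r)=0$, it follows that $\tau(r_+)=\tau(r_-)\le2Kg$, and hence $V(4Kg)\ge\frac12$. The value $a=4Kg$ is admissible, because $4Kg+2Jg\le6Kg\le\epsilon$. So \eqref{E:plus} gives $\|r_+\|_2\le6Kg$. Altogether $F(f)\le40K^2g^2=360K^2\kappa^{4/3}$.
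\end{proof}

Although $\cP$ is not compact, minimizers exist for suitable small tilts. This is a case of the variational principle of Borwein and Preiss \cite{BP}, whose short proof we recall.

\begin{lem}[Tilted costs attain their minima]\label{L:BP}
Given $f_0\in\cP$ and $\kappa>0$, there exist $w=w^*\in M$ with $\|w\|\le\kappa$, and a minimizer $f$ of $F-2\tau(w\,\cdot\,)$ on $\cP$, such that $\kappa\|f-f_0\|_2^2\le2F(f_0)$.
\end{lem}

\begin{proof}
Put $c_j=2^{-j-1}\kappa$. Given $f_0,\dots,f_n\in\cP$, set
\[
G_n=F+\sum_{j=0}^nc_j\|\cdot-f_j\|_2^2,\qquad m_n=\inf_{\cP}G_n,
\]
and choose $f_{n+1}\in\cP$ with $G_n(f_{n+1})\le\min\{G_n(f_n),\,m_n+4^{-n}c_{n+1}\}$. Then
\begin{align*}
m_n+c_{n+1}\|f_{n+2}-f_{n+1}\|_2^2&\le G_{n+1}(f_{n+2})\le G_{n+1}(f_{n+1})\\
&=G_n(f_{n+1})\le m_n+4^{-n}c_{n+1}.
\end{align*}
Hence $f_n$ converges to some $f\in\cP$, and the numbers $G_n(f_{n+1})\le F(f_0)$ are non-increasing. The $G_n$ converge uniformly to a continuous function $G_\infty$, so
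\[
G_\infty(f)=\lim G_n(f_{n+1})=\lim m_n=\inf_{\cP}G_\infty.
\]
In particular $c_0\|f-f_0\|_2^2\le G_\infty(f)\le F(f_0)$. Finally, on $\cP$ we have $\|\cdot-f_j\|_2^2=2\tau(b)-2\tau(f_j\,\cdot\,)$. So $G_\infty$ differs by a constant from $F-2\tau(w\,\cdot\,)$, where $w=\sum_jc_jf_j$.
\end{proof}

Letting the tilt tend to zero now produces an exact solution.

\begin{thm}[Existence and stability]\label{T:stable}
Assume {\rm (B)}. For each $f_0\in\cP$ there is a projection $f\in M$ with
\[
E(f)=b\qquad\mbox{and}\qquad\|f-f_0\|_2\le C'\,\|E(f_0)-b\|_2^{1/4},
\]
where $C'$ depends only on $\beta_0,\beta_1,\lambda$.
\end{thm}

\begin{proof}
We may suppose $\eta:=F(f_0)\in(0,1]$. For $n\ge1$ put $\kappa_n=2^{1-n}\kappa_*\eta^{3/4}$, and let $f_n$ be the minimizer which Lemma \ref{L:BP} produces from $f_{n-1}$ and $\kappa_n$. Proposition \ref{P:optimizer} gives $F(f_n)\le C\kappa_n^{4/3}$. Therefore $\|f_1-f_0\|_2^2\le2\eta^{1/4}/\kappa_*$, and for $n\ge1$,
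\[
\|f_{n+1}-f_n\|_2^2\le\frac{2F(f_n)}{\kappa_{n+1}}\le4C\kappa_n^{1/3}\le4C\,2^{(1-n)/3}\eta^{1/4}.
\]
So $f_n$ converges to some $f\in\cP$ within distance $C'\eta^{1/8}$ of $f_0$, and $F(f)=\lim F(f_n)=0$.
\end{proof}

\begin{cor}[The open window]\label{C:open}
If $b=b^*\in N$ satisfies $1_{(t,1-t)}(b)=1$, then $b=E(f)$ for some projection $f\in M$.
\end{cor}

\begin{proof}
We have $\alpha(1-\alpha)>\lambda$ for $t<\alpha<1-t$. So this interval is a countable disjoint union of intervals $I_j$ whose endpoints $0<\beta_0\le\beta_1<1$ satisfy $\beta_0(1-\beta_1)>\lambda$. Let $e_j=1_{I_j}(b)\in N$. For each $e_j\ne0$, the element $be_j$ satisfies (B) in the corner $e_jNe_j\subset e_jMe_j$. Theorem \ref{T:stable} gives a projection $f_j\le e_j$ with $E(f_j)=be_j$. Take $f=\sum_jf_j$.
\end{proof}

\section{Symmetries and examples}

In \cite[Lemma 4.1]{KM}, passing to the complement of a set with constant marginals interchanges conjugate capacities. For subfactors, complementation is joined by a second reflection, which comes from the basic construction. The two together account for everything outside the window. The next two statements are due to Popa \cite{Po89}, and we include proofs so that \eqref{E:answer} can be checked in full. Neither they nor Lemma \ref{L:ends} require extremality.

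\begin{lem}[Two reflections]\label{L:symmetries}
Let $N\subset M$ be II$_1$ factors of index $1/\lambda<\infty$, and let $f\in M$ be a projection with $E(f)=\alpha1$ and $\alpha>0$. Then $1-\alpha\in\Lambda(M,N)$ and $\lambda/\alpha\in\Lambda(fM_1f,fMf)$. The inclusion $fMf\subset fM_1f$ again has index $1/\lambda$.
\end{lem}

\begin{proof}
The first claim is witnessed by $1-f$. Since $e_Nfe_N=\alpha e_N$, the element $\alpha^{-1}fe_Nf$ is a projection in $fM_1f$. The expectation of $e_N$ onto $M$ is $\lambda$, so this projection has expectation $(\lambda/\alpha)f$. Finally $[M_1:M]=[M:N]$, and cutting by a projection of the smaller factor preserves the index.
\end{proof}

\begin{propn}[Values outside the window]\label{P:discrete}
For any II$_1$ factors with $4\le[M:N]<\infty$, we have $\Lambda(M,N)\cap[0,t)=\{\alpha_k\mid k\ge0\}$.
\end{propn}

\begin{proof}
Let $\Lambda_\lambda$ be the union of the invariants of all inclusions of index $1/\lambda$. By Lemma \ref{L:symmetries}, the map $\psi(\alpha)=1-\lambda/\alpha$ sends $\Lambda_\lambda\setminus\{0\}$ into $\Lambda_\lambda\subset[0,1]$. In particular, the nonzero points of $\Lambda_\lambda$ are at least $\lambda$. On $(0,t)$ we have $\psi(\alpha)<\alpha$. The iterates of a point of $\Lambda_\lambda\cap(0,t)$ must therefore reach $0$, for otherwise they would decrease to a fixed point of $\psi$ in $[\lambda,t)$. Such a point is one of the $\alpha_k$.

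Conversely, suppose $\alpha_k$ occurs for every inclusion of index $1/\lambda$, as is clear when $k=0$. Put $\beta=1-\alpha_k$, and let $\tilde N\subset\tilde M$ be the amplification of $N\subset M$ by $1/\beta$. It is the basic construction of some $P\subset\tilde N$ of the same index. There is a projection $f\in\tilde N$ whose expectation onto $P$ is $\beta$. Since $f$ has trace $\beta$, the inclusion $f\tilde Nf\subset f\tilde Mf$ is isomorphic to $N\subset M$. Lemma \ref{L:symmetries} now gives $\alpha_{k+1}=\lambda/\beta\in\Lambda(M,N)$.
\end{proof}

The two endpoints of the window come from known structure of Jones' subfactors.

\begin{lem}[Endpoints]\label{L:ends}
For any II$_1$ factors with $4\le[M:N]<\infty$, both $t$ and $1-t$ belong to $\Lambda(M,N)$.
\end{lem}

\begin{proof}
Iterating the downward basic construction yields Jones projections $e_0\in M$ and $e_1,e_2,\ldots\in N$, with $E(e_0)=\lambda$. Let $R$ be generated by all of them, and $R_\lambda$ by $e_1,e_2,\ldots$. These are factors, and the pair $R_\lambda\subset R$ depends only on $\lambda$ \cite{Jones}. Each word in the $e_i$ is a multiple of one containing $e_0$ at most once, so $E(R)=R_\lambda$. It is thus enough to show $t\in\Lambda(R,R_\lambda)$.

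If $\lambda<\frac14$, Pimsner and Popa \cite[\S5]{PP} showed that $R_\lambda'\cap R$ contains a projection of trace $t$. Its expectation is central in $R_\lambda$, hence equals $t$.

If $\lambda=\frac14$, take $e_i$ to be the projection onto antisymmetric tensors in the places $i,i+1$ of $\bigotimes_{i\ge0}M_2(\C)$. By Schur--Weyl duality, $R_\lambda\subset R$ is then $Q^H\subset(M_2(\C)\otimes Q)^H$, where $Q=\bigotimes_{i\ge1}M_2(\C)$ and $H=SU(2)/\{\pm1\}$ acts by conjugation in each place. The action on $Q$ is minimal, meaning faithful with $(Q^H)'\cap Q=\C$, because $Q^H$ contains the finite permutations of the places. Masuda and Tomatsu \cite{MT} proved that any two minimal actions of a second countable compact group on the hyperfinite II$_1$ factor are conjugate. So we may replace $Q$ by any other model.

Let $\Sigma$ be the sphere of traceless self-adjoint unitaries in $M_2(\C)$, with its uniform measure. Take for $Q$ the hyperfinite factor $L^\infty(\Sigma^{\Z})\rtimes\Z$ of the Bernoulli shift, with $H$ acting on all the coordinates $x_n$ at once. This action is faithful. The shift unitary $v$ is $H$-invariant, and by mixing its commutant in $Q$ is the algebra it generates. Only the scalars in that algebra commute with the invariant function $\operatorname{tr}(x_0x_1)$, so the action is minimal. The coordinate $x_0$, viewed as an element of $M_2(\C)\otimes Q$, is an invariant self-adjoint unitary with vanishing partial trace. Hence $\frac12(1+x_0)$ is a projection with expectation $\frac12=t$.
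\end{proof}

We can now assemble the main result.

\begin{thm}[All or nothing]\label{T:main}
Assume {\rm (A1)} or {\rm (A2)}. Every $b\in N$ with $t\le b\le1-t$ is of the form $E(f)$ for a projection $f\in M$.
\end{thm}

\begin{proof}
Cut by the spectral projections of $b$ for the open interval $(t,1-t)$ and for its endpoints. Corollary \ref{C:open} applies in the first corner. In the others, $b$ is the scalar $t$ or $1-t$. Under (A1) these corners have index $1/\lambda$ and Lemma \ref{L:ends} applies; under (A2) the scalars are $0$ and $1$. The sum of the resulting projections has expectation $b$.
\end{proof}

\begin{cor}[Popa's invariant]\label{C:Lambda}
If $N\subset M$ is extremal and $4\le[M:N]<\infty$, then $\Lambda(M,N)$ is given by \eqref{E:answer}. If it is irreducible of infinite index, then $\Lambda(M,N)=[0,1]$. In either case $M$ contains a self-adjoint unitary $u$ with $E(u)=0$.
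\end{cor}

\begin{proof}
Combine Theorem \ref{T:main} with Proposition \ref{P:discrete} and the reflection $\alpha\mapsto1-\alpha$. For the last claim take $u=2f-1$, where $E(f)=\frac12$.
\end{proof}

Formula \eqref{E:answer} shows that the interval in Theorem \ref{T:main} cannot be enlarged under (A1). As an example, we obtain an equivariant form of the results of \cite{KRS} and \cite[Appendix]{MR}, in which the projections make up a single orbit.

\begin{cor}[Sums of projections revisited]
Let $\rho$ be an outer action of a finite group $\Gamma$ of order $n\ge4$ on a II$_1$ factor $M$. If $s(n-s)\ge n$, then some projection $f\in M$ satisfies $\sum_{\gamma\in\Gamma}\rho_\gamma(f)=s1$.
\end{cor}

\begin{proof}
The fixed point algebra is an irreducible subfactor of index $n$, with expectation $\frac1n\sum_\gamma\rho_\gamma$. The hypothesis on $s$ says that $s/n\in[t,1-t]$.
\end{proof}

Finally, the locally trivial subfactors studied in \cite{Po89} show why extremality is needed. Let $M$ be hyperfinite, let $p\in M$ be a projection of trace $t\in(0,\frac12)$, and choose an isomorphism $\phi:pMp\to(1-p)M(1-p)$. The subfactor $N=\{x+\phi(x)\mid x\in pMp\}$ has index $1/(t(1-t))>4$. If $u\in M$ has diagonal blocks $u_{11}$ and $u_{22}$ relative to $p$, then $E(u)=0$ means
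\[
t\,u_{11}+(1-t)\,\phi^{-1}(u_{22})=0.
\]
For a unitary $u$ this would give $\|u_{22}\|\le t/(1-t)<1$. But $1-p$ and $u^*(1-p)u$ both have trace greater than $\frac12$. Their ranges therefore intersect, which forces $\|u_{22}\|=1$. Thus $\frac12\notin\Lambda(M,N)$.

\section{Afterword}

Together with Popa's result below index four, Corollary \ref{C:Lambda} determines $\Lambda(M,N)$ for every extremal subfactor of finite index. Since (A2) holds whenever $N$ is abelian, Theorem \ref{T:main} also gives another proof of the carpenter theorem of \cite{Rav}. Two questions are not settled here. For a general non-extremal inclusion we do not know which part of the window survives. And for an irreducible subfactor of integer index, Popa has asked whether $M$ has an orthonormal basis over $N$ consisting of unitaries \cite{Po23}. Corollary \ref{C:Lambda} supplies two orthonormal unitaries, $1$ and $u$. A full basis would amount to a partition of unity in $M_1$ into projections with expectation $\lambda$ onto $M$. That value lies outside the window, where the count in Lemma \ref{L:exchange} is of no help.

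\end{document}
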